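\documentclass{amsart}
\usepackage{amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\def\co{\colon\thinspace}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title{Adjoint classes and finite symplectic symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Let $X$ be a minimal closed symplectic $4$-manifold with
$c_1^2(X)>0$, other than $\mathbb{C}P^2$ or $S^2\times S^2$. We prove that every
finite group of symplectomorphisms of $X$ has order at most $c\cdot c_1^2(X)$,
where $c$ is an absolute constant. This extends Xiao's Hurwitz-type theorem for
complex surfaces of general type to the symplectic category, with a larger
constant. We express the canonical class of $X$ through an adjoint class $K+B$ on
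a resolution of the quotient, and use pseudoholomorphic curves to bound the volume
of such a class from below. The same bound applies to negatively monotone
symplectic $4$-orbifolds.
\end{abstract}
\maketitle

\section{Introduction}

Let $(X,\omega)$ be a closed connected symplectic $4$-manifold with canonical class
$K_X$, and let $G$ be a finite group acting effectively on $X$ and preserving
$\omega$. If $X$ is minimal and $K_X^2>0$, then either $X$ is $\mathbb{C}P^2$ or
$S^2\times S^2$, which admit actions of arbitrarily large finite groups, or else
$X$ is neither rational nor ruled. In the latter case $X$ is said to be of
\emph{general type}.

Hurwitz's theorem bounds the order of a group acting on a Riemann surface of genus
$g\geq2$ by $84(g-1)$. Xiao \cite{X} proved the corresponding bound
$|G|\leq42^2K_X^2$ for holomorphic actions on minimal complex surfaces of general
type, and Hacon, McKernan and Xu \cite{HMX} obtained a linear bound in every
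dimension. The question of whether bounds of this kind survive for smooth or
symplectic actions on $4$-manifolds has been pursued by W. Chen
\cite{C1,C2,C3}. In the symplectic case he obtained, under suitable hypotheses,
bounds for actions of prime order. These depend on the homology of $X$ and on the
class of $\omega$.

Here we show that the linear bound holds for all symplectic $4$-manifolds of
general type.

\begin{theorem}\label{main} There is an absolute constant $c$ with the following
property. If a finite group $G$ acts effectively by symplectomorphisms on a minimal
symplectic $4$-manifold $X$ of general type, then
\[ |G|\leq c\,K_X^2=c\,\bigl(2\chi(X)+3\sigma(X)\bigr).\]
\end{theorem}

To our knowledge no bound depending only on $K_X^2$ was known before, even for
groups of prime order. Complex surfaces of general type with given $K_X^2$ form a
bounded family, but nothing of the kind holds symplectically: Gompf's examples
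\cite{G}, which are minimal by \cite{U}, have arbitrary fundamental group and
arbitrarily large Euler characteristic for each fixed value of $K_X^2>0$. Squares
of Hurwitz curves show that linear growth is optimal and that $c\geq42^2$. Our
constant is enormous, and we do not determine whether Xiao's value is still the
correct one.

The approach is suggested by Usher's proof \cite{U} of the minimality of
symplectic sums. There the canonical class of a sum is recovered from the adjoint
classes $K_{X_i}+F_i$ of the summands. The sign of an adjoint class on
pseudoholomorphic curves is then controlled by Taubes' theorem, or by the light
cone lemma when the summand is rational or ruled. We let a resolution $Y$ of $X/G$
play the part of a summand, and the branch locus that of the gluing surface. What
we need, however, is a quantitative form of positivity, which we now state.

Fix a compatible almost complex structure $J$ on a closed connected symplectic
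$4$-manifold $Y$. By a \emph{curve} we mean a closed irreducible $J$-holomorphic
curve, and we identify curves with their classes in $H^2(Y;\mathbb{R})$. A class is
\emph{effective} if it is a nonnegative real combination of curves, and \emph{nef}
if it pairs nonnegatively with every curve. A \emph{Zariski decomposition} of a
class $\alpha$ is an expression $\alpha=P+N$ in which $P$ is nef and $N$ is a
nonnegative combination of curves that are orthogonal to $P$ and have negative
definite intersection matrix. The number $\vol(\alpha)=P^2$ does not depend on the
decomposition. We call $1$ and the numbers $1-1/n$ ($n=1,2,\ldots$)
\emph{standard}.

\begin{theorem}\label{volume} There is an absolute constant $v>0$ with the
following property. Let $Y$ and $J$ be as above, let $D_1,\ldots,D_k$ be embedded
curves meeting transversely and without triple points, and let $B=\sum b_iD_i$ have
standard coefficients. If $K_Y+B$ has a Zariski decomposition and
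$\vol(K_Y+B)>0$, then $\vol(K_Y+B)\geq v$.
\end{theorem}

For projective surfaces this is a theorem of Alexeev \cite{A}; see also Koll\'ar
\cite{K} and Alexeev--Mori \cite{AM}. Two of the steps below are adapted from those
papers, namely lowering the coefficients away from $1$, and the count of blowups in
Section \ref{count}. Their results cannot simply be quoted, since $J$ is not
integrable. We have no vanishing theorems and no Bogomolov--Miyaoka--Yau
inequality, and when $b^+>1$ we have neither a Hodge index theorem nor a
Riemann--Roch existence theorem for curves. When $b^+=1$ we use the Seiberg--Witten
wall-crossing formula in place of Riemann--Roch, as Zhang does in \cite{Z}.

We mention two consequences. The first concerns the manifolds studied in \cite{U}.

\begin{cor}\label{sums} Let $Z=X_1\#_{F_1=F_2}X_2$ be a symplectic sum along
surfaces of positive genus. Assume that neither $X_i\setminus F_i$ contains a
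symplectic $(-1)$-sphere, and that neither $F_i$ is a section of an $S^2$-bundle
structure on $X_i$. Assume also that $b_2(Z)>2$ and that
\[ a=(K_{X_1}+F_1)^2+(K_{X_2}+F_2)^2>0.\]
Then every finite group acting effectively on $Z$ and preserving some positively
oriented symplectic form has order at most $ca$.
\end{cor}

The second is an analogue of the fact that hyperbolic $2$-orbifolds have area
bounded below. It applies whether or not the orbifold is a global quotient.

\begin{cor}\label{orb} If $(O,\omega)$ is a closed connected effective symplectic
$4$-orbifold whose orbifold canonical class satisfies $K_O=[\omega]$, then
$\int_O\omega^2\geq v$.
\end{cor}

Section \ref{quot} reduces Theorem \ref{main} to Theorem \ref{volume}, which is
proved in Section \ref{vol}. That proof divides according to whether $K_Y$ becomes
effective after adding a small multiple of $\sum D_i$. If it does, we reduce to a
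calculation with ADE configurations. If it does not, then $Y$ is rational or ruled,
and we show that a class of small volume comes from a surface of bounded second
Betti number. The corollaries are proved in Section \ref{cors}.

\section{Quotients of minimal manifolds have nef adjoint classes}\label{quot}

Let $(O,\omega)$ be a closed connected effective symplectic $4$-orbifold, and let
$\Sigma$ be the set of points with nontrivial isotropy. This consists of a finite
set $\Sigma_0$ together with symplectic surfaces, along each of which a cyclic
group rotates the normal plane. Symplectic resolutions of $O$ are constructed in
\cite{C3}. We need one which is also pseudoholomorphic, so we give the
construction, following the method used for cyclic isotropy groups in \cite{LP}.

First we make $\omega$ K\"ahler near $\Sigma$. Around the points of $\Sigma_0$
choose equivariant Darboux charts $\mathbb{C}^2/H$ with $H\subset U(2)$. On each
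two-dimensional stratum $S$ choose a complex structure, and on its normal orbifold
line bundle a holomorphic structure and a Hermitian metric, all agreeing with the
flat ones in these charts. The form $\omega|_S+\frac i2\partial\bar\partial|u|^2$
on the total space, where $u$ is the fiber variable, is K\"ahler near the zero
section and is the flat form near $\Sigma_0$. The equivariant Moser argument
identifies it with $\omega$ near $S$, without altering the charts near $\Sigma_0$.
We thus get an integrable compatible complex structure near $\Sigma$, which we
extend to a compatible almost complex structure $J_O$ on $O$.

Near $\Sigma$ the underlying space $|O|$ is now a normal complex surface. Choose a
resolution $\pi\co Y\to|O|$, an isomorphism away from $\Sigma_0$, such that
$\pi^{-1}(\Sigma)$ has smooth components and normal crossings. Then $Y$ is a closed
manifold with an induced almost complex structure $J$.

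To obtain a compatible symplectic form on $Y$, note that invariant local potentials
for $\omega$ descend to continuous strictly plurisubharmonic functions on $|O|$.
Choose an exceptional divisor $E$ with $-E$ ample relative to $\pi$, and a
relatively positive curvature form $\theta$ for $\mathcal{O}(-E)$ supported near
$\pi^{-1}(\Sigma_0)$. For small $\delta>0$, the current $\pi^*\omega+\delta\theta$
has continuous strictly plurisubharmonic local potentials near $\pi^{-1}(\Sigma)$,
and it is smooth off that set. Richberg's regularization (\cite{R}; see also
\cite{V}) makes it a smooth K\"ahler form there, leaving it unchanged outside a
small neighborhood of $\pi^{-1}(\Sigma)$. The result is a symplectic form on $Y$
compatible with $J$.

Now let $B$ be supported on $\pi^{-1}(\Sigma)$, with coefficient $1-1/n$ on the
strict transform of a stratum with isotropy of order $n$, and coefficient $1$ on
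each exceptional curve $E_j$. A power of the orbifold canonical bundle descends to
$|O|$. Its pullback is identified with the same power of the canonical bundle of
$Y$ off $\pi^{-1}(\Sigma)$, and the identification is meromorphic along that set.
The ramification formula therefore gives
\begin{equation}\label{can} K_Y+B=\pi^*K_O+\sum_j a_jE_j. \end{equation}
Here the $a_j$ are log discrepancies of quotients of $\mathbb{C}^2$ by finite
groups, and so are positive. The $E_j$ are orthogonal to $\pi^*K_O$ and have
negative definite intersection matrix. Thus:

\begin{prop}\label{resolve} The pair $(Y,B)$ is of the type considered in Theorem
\ref{volume}. If $\pi^*K_O$ is nef, then (\ref{can}) is a Zariski decomposition,
and $\vol(K_Y+B)=K_O^2$.
\end{prop}

Suppose that $O=X/G$, with $X$ minimal of general type, and lift $J_O$ to $X$.
Since $X$ is neither rational nor ruled, $K_X$ is effective by \cite{T,LL2} (see
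(b) below). A curve $C\subset X$ with $K_X\cdot C<0$ would therefore have $C^2<0$,
and by adjunction it would be an embedded $(-1)$-sphere. So $K_X$ is nef.

If $C\subset Y$ is a curve not contracted by $\pi$, the preimage of $\pi(C)$ in $X$
is pseudoholomorphic away from the preimage of $\Sigma$ and complex analytic near
it. It is thus a finite union $\tilde C$ of curves, and $\pi^*K_O\cdot C$ is a
positive multiple of $K_X\cdot\tilde C\geq0$. We conclude:

\begin{prop}\label{reduction} If $G$ acts on $X$ as in Theorem \ref{main}, then
there is a pair $(Y,B)$ as in Theorem \ref{volume} with
$\vol(K_Y+B)=K_X^2/|G|$.
\end{prop}

\section{Positive volumes of adjoint classes are bounded below}\label{vol}

Fix $Y,J,B$ as in Theorem \ref{volume}, with $\vol(K_Y+B)>0$. Write $K=K_Y$, discard
the curves with $b_i=0$, and put $D=\sum D_i$, so that $\frac12D\leq B\leq D$. We use
the following facts about $J$.

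\begin{itemize}
\item[(a)] Distinct curves intersect nonnegatively. The arithmetic genus
$p(C)=1+\frac12(C^2+K\cdot C)$ of a curve is a nonnegative integer, and it vanishes
only for embedded spheres. In particular a curve with $C^2<0$ and $K\cdot C<0$ is a
\emph{$(-1)$-curve}, meaning that $C^2=K\cdot C=-1$.
\item[(b)] If $Y$ is not rational or ruled (we include blowups in these terms),
then $K$ is effective.
\item[(c)] Suppose that $Y$ is rational or ruled. Let $f$ be the fiber class if $Y$
is irrational ruled, and let $f=0$ otherwise. Then every integral class $A$ with
$A^2\geq K\cdot A$, $[\omega]\cdot A>[\omega]\cdot K$ and $A\cdot f\geq0$ is
effective.
\item[(d)] Any finite collection of curves can be realized by compact complex
curves in a noncompact complex surface, with the same genera, intersection numbers
and topological types of singularities.
\end{itemize}

Facts (b) and (c) follow from Taubes' existence theorem for curves \cite{T,LL2} and
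the wall-crossing formula \cite{LL1}; see \cite[Section 2]{Z}. In (c) the invariant
of $K-A$ vanishes because that class has negative area, and the wall-crossing number
is $\pm(1+A\cdot f)^h$, where $h=b_1(Y)/2$. Fact (d) follows from the local
description of singularities in \cite{MW}; see \cite{S}. We use it only for
arguments taking place near finitely many curves.

We begin with some linear algebra. Call a class \emph{pseudoeffective} if it is a
limit of effective classes. Let $\mathcal{N}$ be a finite set of curves with
negative definite intersection matrix. If $\Psi$ is a real combination of these
curves, then
\begin{equation}\label{neg}
\Psi\cdot E\leq0\mbox{ for all }E\in\mathcal{N}\quad\Longrightarrow\quad\Psi\geq0,
\end{equation}
as one sees by pairing $\Psi$ with its negative part. Write $\alpha^*$ for the
orthogonal projection of $\alpha$ to $\mathcal{N}^\perp$. By (\ref{neg}), $C^*-C$ is
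a nonnegative combination of $\mathcal{N}$ for every curve $C\notin\mathcal{N}$. It
follows that projection preserves effective, pseudoeffective and nef classes, and
that projections of distinct curves intersect nonnegatively. The next lemma is
classical for algebraic surfaces, and its proof is the usual one.

\begin{lemma}\label{zar} Every pseudoeffective class $\alpha$ has a Zariski
decomposition. If $\alpha=P+N$ is one, and $\alpha-Q$ is effective with $Q$ nef,
then $P^2\geq Q^2$. In particular $\vol(\alpha)$ is well defined, and it does not
decrease when an effective class is added to $\alpha$.
\end{lemma}

\begin{proof} Start with $\mathcal{N}=\varnothing$. If $\alpha^*\cdot C<0$ for a
curve $C$, then $(C^*)^2<0$, since otherwise $C^*$ would be nef. Adding $C$ to
$\mathcal{N}$ keeps $\mathcal{N}$ negative definite and subtracts a positive
multiple of $C^*$ from $\alpha^*$. The process stops after at most $b_2(Y)$ steps,
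with $\alpha^*$ nef.

For the second statement, cancel common components to write $P-Q=Z_1-N_1$, where
$Z_1$ and $N_1$ are effective without common components and $N_1\leq N$. Then
$0\geq-Q\cdot N_1=(Z_1-N_1)\cdot N_1\geq-N_1^2$, so $N_1=0$. Hence
$P^2-Q^2=(P+Q)\cdot Z_1\geq0$.
\end{proof}

We shall blow down curves only numerically. If $e$ is a $(-1)$-curve, replace the
lattice $H^2(Y;\mathbb{Z})/\mathrm{torsion}$ by $e^\perp$, the class $K$ by $K-e$,
and each other curve $C$ by its projection $C+(C\cdot e)e$. The inequalities in (a)
continue to hold, so the process can be repeated. We call the result of finitely
many such steps a \emph{model} $M$, and write $K_M$ for its canonical class. A class
on $M$ is effective, pseudoeffective or nef on $M$ exactly when it is so on $Y$. In
a complex surface furnished by (d), these operations are ordinary blowdowns.

\begin{lemma}\label{model} Let $0\leq\Delta\leq D$, and suppose that $K+\Delta$ has
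Zariski decomposition $P+N$. Then there is a model $M$ on which
\[ P=K_M+\Gamma,\qquad 0\leq\Gamma\leq\Delta_M,\]
where $\Delta_M$ is the image of $\Delta$. The difference $\Delta_M-\Gamma$ is
supported on a negative definite set $\mathcal{N}$ of curves $E$ with $P\cdot E=0$
and $K_M\cdot E\geq0$. Any curve $E$ on $M$ with $E^2<0$, having coefficient
$\gamma$ in $\Gamma$, satisfies
\begin{equation}\label{selfint} (1-\gamma)|E^2|\leq2+P\cdot E.\end{equation}
\end{lemma}

\begin{proof} Blow down components of $N$ for as long as one of them is a
$(-1)$-curve. Let $\mathcal{N}$ consist of the remaining components, and let
$\Gamma$ be the image of $\Delta-N$. For $E\in\mathcal{N}$ we have $K_M\cdot E\geq0$
by (a), so $\Gamma\cdot E\leq0$. Then (\ref{neg}), applied to the part of $\Gamma$
supported on $\mathcal{N}$, gives $\Gamma\geq0$. Finally,
$P\cdot E\geq K_M\cdot E+\gamma E^2\geq-2-(1-\gamma)E^2$.
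\end{proof}

We now separate two cases. By (b), the first includes every $Y$ which is not
rational or ruled.

\subsection{Case 1: $K+\frac18D$ is effective}
Since $K+\frac14D=\frac67(K+\frac18D)+\frac17(K+D)$, Lemma \ref{zar} gives
\[ \vol(K+B)\geq\vol(K+\tfrac14D)\geq\tfrac1{49}\vol(K+B)>0.\]
Apply Lemma \ref{model} to $\Delta=\frac14D$. It suffices to bound the resulting
$P^2>0$ from below.

For $E\in\mathcal{N}$, (\ref{selfint}) gives $|E^2|\leq2$, and then
$0\leq K_M\cdot E\leq\gamma|E^2|<1$. So $K_M\cdot E=0$ and $E^2=-2$, and the
connected components of $\mathcal{N}$ are ADE configurations. Write
$4\Gamma=\Theta=D'+\theta$, where $D'$ is the sum of the components of $D$ on $M$
that are not in $\mathcal{N}$, and $\theta$ is supported on $\mathcal{N}$. The
coefficients of $\theta$ lie in $[0,1]$, and $\Theta$ is orthogonal to
$\mathcal{N}$.

On a component of type $D_n$ or $E_n$, the coefficients of $\theta$ lie in
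$\frac1{12}\mathbb{Z}$, since the determinant of the Cartan matrix divides $12$.
Consider a component $E_1,\ldots,E_n$ of type $A_n$, with coefficients $\theta_i$,
and set $\theta_0=\theta_{n+1}=0$. The numbers
\[ w_i=D'\cdot E_i=2\theta_i-\theta_{i-1}-\theta_{i+1}\]
are nonnegative integers with sum $\theta_1+\theta_n\leq2$. If the sum is $0$, then
all $\theta_i=0$. If it is $2$, then all $\theta_i=1$ by concavity. If it is $1$,
say $w_j=1$, then $\theta_j=j(n+1-j)/(n+1)\leq1$. In this case either $(j,n)=(2,3)$
and the $\theta_i$ are half-integers, or else $E_j$ is an end of the chain and
$\theta_j=1-1/(n+1)$. Consequently, for any component $C$ of $D'$,
\begin{equation}\label{ade}
\theta\cdot C=\frac z{12}+\sum_{i=1}^r\Bigl(1-\frac1{n_i}\Bigr)
\end{equation}
for some integers $z\geq0$, $r\geq0$ and $n_i\geq2$.

If $P\cdot D'=0$, then $P^2=P\cdot K_M=K_M^2+\frac14K_M\cdot D'$, which is at least
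$\frac14$. Otherwise choose a component $C$ of $D'$ with $P\cdot C>0$. As
$K+\frac18D$ is effective,
\[ P^2=P\cdot(K+\tfrac14D)\geq\tfrac18P\cdot D\geq\tfrac18P\cdot C,\]
and it remains to bound $P\cdot C$ from below.

If $C^2>0$ on $M$, then $C$ is nef there. The class $K_M+\frac18\Theta$ is
effective, being the projection of $K+\frac18D$. Hence
$P\cdot C\geq\frac18\Theta\cdot C\geq\frac18$.

If $C^2\leq0$, then
\[ 4P\cdot C=4K_M\cdot C+D'\cdot C+\theta\cdot C\geq-8-3C^2+\frac r2.\]
So either $4P\cdot C\geq1$, or $r\leq17$. In the latter case (\ref{ade}) shows that
$4P\cdot C$ is an element of $\frac1{12}\mathbb{Z}$ minus a sum of at most $17$
reciprocals of positive integers. The set of such sums is bounded and contains no
infinite strictly increasing sequence. The positive numbers of this form therefore
have a positive minimum. We have shown:

\begin{prop}\label{caseone} There is an absolute constant $v_1>0$ such that
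$\vol(K+B)\geq v_1$ whenever $K+\frac18D$ is effective.
\end{prop}

\subsection{Case 2: $K+\frac18D$ is not effective}
Now $Y$ is rational or ruled, so $b^+(Y)=1$ and the light cone lemma is available.
On a model $M$ whose lattice has rank $\rho(M)$, we have
$K_M^2=10-4b_1(Y)-\rho(M)\leq9$.

By (c), every rational class in the open forward cone
$\{\alpha^2>0,\ \alpha\cdot[\omega]>0\}$ is effective, and hence so is every class
in that cone. It follows that nef classes lie in its closure. Call a class
\emph{big} if it lies in the interior of the effective cone. A big class pairs
positively with every nonzero nef class.

A pseudoeffective class $\alpha=P+N$ is big exactly when $P^2>0$. Indeed, if
$P^2>0$ then $P$ lies in the open forward cone. Conversely, let $\alpha$ be big.
Then $P\neq0$, as otherwise $\alpha$ would be orthogonal to the projection of
$[\omega]$ away from the components of $N$, which is a nonzero nef class. So
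$P^2=P\cdot\alpha>0$. In particular $K+B$ and $K+D$ are big.

A \emph{fiber class} will mean an integral nef class $F$ with $F^2=0$ and
$K\cdot F=-2$. Curves orthogonal to $F$ are called \emph{vertical}, and the others
\emph{horizontal}.

\begin{lemma}\label{null} (i) A nonzero nef class $Q$ with $Q^2=0$ and $K\cdot Q<0$
is a positive multiple of a fiber class.

(ii) If $F$ is a fiber class on a model $M$ with $\rho(M)>2$, then $M$ has a
vertical $(-1)$-curve.
\end{lemma}

\begin{proof} (i) If $f\neq0$ and $Q\cdot f=0$, then $Q$ is a multiple of $f$ by the
light cone lemma. So assume that $f=0$ or $Q\cdot f>0$. We claim that no integral
class $A_0$ satisfies $\frac12K\cdot Q<Q\cdot A_0<0$. Given such an $A_0$,
Dirichlet's approximation theorem supplies integral classes
$A_i=A_0+q_iQ+\delta_i$ with $q_i\to\infty$ and $\delta_i\to0$. Then
\[ A_i^2-K\cdot A_i=q_i\bigl(2Q\cdot A_0-K\cdot Q+o(1)\bigr)\to+\infty.\]
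By (c), $A_i$ is effective for large $i$. But $Q\cdot A_i\to Q\cdot A_0<0$, a
contradiction.

The values of $Q$ on integral classes therefore form a discrete group
$\lambda\mathbb{Z}$ with $\lambda\geq\frac12|K\cdot Q|$. By unimodularity
$F=Q/\lambda$ is integral. We have $-2\leq K\cdot F<0$, and $K\cdot F$ is even
because $F^2=0$.

(ii) Choose an integral class $V$ on $M$ which is orthogonal to $F$ and not
proportional to it. For large $q$ both $qF+V$ and $qF-V$ are effective, by (c).
Adding them expresses $2qF$ as a positive combination of vertical curves, not all
proportional to $F$. Those which are not proportional to $F$ have negative square,
and together they contribute a positive multiple of $F$. So one of them pairs
negatively with $K_M$.
\end{proof}

\begin{lemma}\label{scale} Let $L$ be a nef class on a model $M$ with $L^2>0$. Let
$\tau$ be the least number for which $K_M+\tau L$ is pseudoeffective, and assume
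$\tau>0$. By successively blowing down $(-1)$-curves $e$ with $\tau L\cdot e<1$, one
reaches a model $M'$ on which the image $L'$ of $L$ satisfies one of the following:
\begin{itemize}
\item[(i)] $K_{M'}+\tau L'=0$;
\item[(ii)] $K_{M'}+\tau L'=\lambda F$, with $\lambda>0$ and $F$ a fiber class.
\end{itemize}
In case (ii), $K_M+\tau L-\lambda F$ is effective and $\tau L\cdot F=2$.
\end{lemma}

\begin{proof} A curve pairing negatively with $K_M+\tau L$ has negative square and
pairs negatively with $K_M$, so it is a $(-1)$-curve. Blow it down and repeat. We
arrive at a nef class $Q=K_{M'}+\tau L'$, the nef part of the Zariski decomposition
of $K_M+\tau L$. That class is not big, so $Q^2=0$. If $Q\neq0$, then
$K\cdot Q=-\tau L'\cdot Q<0$, and Lemma \ref{null} applies.
\end{proof}

\subsection{Case 2, continued: lowering the coefficients}
Put $\epsilon=1/1300$. Our next aim is to replace $B$ by a divisor with coefficients
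at most $1-\epsilon$. We use the arithmetic fact behind Hurwitz's theorem: if
$g\geq0$ is an integer, a positive number of the form
$2g-2+(\mbox{a sum of standard numbers})$ is at least $\frac1{42}$. We also need the
following known local statement about complex surfaces, for whose terminology see
\cite{KM}.

\begin{lemma}\label{local} Let $Z$ be a normal complex surface, $C\subset Z$ a
compact irreducible curve, and $\Delta'$ a divisor with standard coefficients not
containing $C$. Suppose that $(Z,\Delta'+(1-s)C)$ is numerically log canonical for
some $0<s<\frac16$. Then $(K_Z+\Delta'+C)\cdot C$ equals $2g-2$ plus a sum of
standard numbers, where $g$ is the geometric genus of $C$.
\end{lemma}

\begin{proof} We must show that the different on the normalization of $C$ has
standard coefficients. At a point of $C$ the surface $Z$ is numerically log
terminal, so it is a quotient $\mathbb{C}^2/H$ with $H$ containing no reflections
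\cite[Section 4.1]{KM}. The preimages $\tilde C,\tilde\Delta'$ again form a log
canonical pair, so
\[ (1-s)\mult\tilde C+\mult\tilde\Delta'\leq2.\]
If $\tilde C$ is singular, it is therefore a double point $x^2=y^k$ and
$\tilde\Delta'=0$. Its log canonical threshold $\frac12+\frac1k$ exceeds $\frac56$,
so $k=2$, and the different has coefficient $1$ on each branch.

If $\tilde C$ is smooth, the coefficient of the different is $1-(1-x)/|H|$, where
$x$ is the local intersection number $\tilde\Delta'\cdot\tilde C$. So it suffices to
show that $x$ is standard. Since $\mult\tilde\Delta'<\frac76$, there are only two
possibilities when $\tilde\Delta'\neq0$.

The first is that $\tilde\Delta'$ is one smooth branch, with coefficient
$b\geq\frac12$ and order of contact $r$ with $\tilde C$. Log canonicity gives
$b-\frac1r\leq s$. So $r=1$ or $(b,r)=(\frac12,2)$, and $x$ is $b$ or $1$.

The second is that $\tilde\Delta'$ is half of a curve of multiplicity two, meeting
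$\tilde C$ with intersection number $r\geq2$. If $r\geq3$, one blowup produces a
point of multiplicity at least $2(1-s)+\frac12>2$, which is impossible. So $x=1$.
\end{proof}

\begin{lemma}\label{lower} Let $\Delta\leq D$ have standard coefficients, with
coefficient $1$ on a curve $C$. If $K+\Delta$ is big, then so is
$K+\Delta-\epsilon C$.
\end{lemma}

\begin{proof} Otherwise there is $s\in(0,\epsilon]$ for which $K+\Delta-sC$ is
pseudoeffective but not big. Write its Zariski decomposition as $Q+N$, so that
$Q^2=0$.

Suppose first that $Q\neq0$. Then $sQ\cdot C=Q\cdot(K+\Delta)>0$, so
$K\cdot Q=-(\Delta-sC)\cdot Q<0$. By Lemma \ref{null}, $Q$ is a multiple of a fiber
class $F$, and $(\Delta-sC)\cdot F=2$. Hence $sC\cdot F=\Delta\cdot F-2\geq\frac1{42}$
while $(1-s)C\cdot F\leq2$. This forces $s\geq\frac1{85}$, a contradiction.

So $Q=0$ and $K+\Delta=N+sC$. As this class is big, $C$ and the components of $N$
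do not together form a negative definite set. The projection $C^*$ of $C$ away from
those components is thus a nonzero nef class, and
\[ \eta:=(K+\Delta)\cdot C^*=s(C^*)^2>0.\]
Use (d) to realize $D$ and $N$ in a complex surface, and contract $N$ by Grauert's
criterion. The image of $\Delta-sC$ is numerically log canonical, because its
crepant pullback $\Delta-sC-N$ is bounded above by the normal crossing divisor $D$.
Lemma \ref{local} now gives $\eta\geq\frac1{42}$.

Pass to the model $M$ given by Lemma \ref{model} for $\Delta-sC$, and let $L$ be the
image of $C$ there. We have
\[ K_M+(1-s)L+\Gamma'=0,\qquad C^*=L+\Xi,\]
where $\Gamma'$ has coefficients in $[0,1]$ and does not contain $L$, and
$\Xi\geq0$ is supported on $\mathcal{N}$. By (\ref{neg}), $\Gamma'\geq(1-s)\Xi$.
Pairing the first equation with $L$ and using $\eta=s(L^2+\Xi\cdot L)$ gives
\[ 2p(L)-2+(\Gamma'+s\Xi)\cdot L=\eta.\]
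Therefore $2p(L)-2\leq\eta$, and both $\Gamma'\cdot L$ and $\Xi\cdot L$ are at most
$\eta+2$. It follows that
\begin{equation}\label{large}
L^2=\eta/s-\Xi\cdot L\geq1299\eta-2\geq4\eta+28.
\end{equation}

We claim also that each component $E$ of $\Gamma'$ satisfies
\begin{equation}\label{few} E\cdot L\leq2\eta+4.\end{equation}
This is clear if its coefficient $\gamma$ is at least $\frac12$. If
$\gamma<\frac12$, then $E\in\mathcal{N}$, and $|E^2|\leq3$ by (\ref{selfint}). The
coefficient $\xi$ of $E$ in $\Xi$ satisfies $(1-s)\xi\leq\gamma$, and
$(L+\Xi)\cdot E=0$ gives $E\cdot L\leq\xi|E^2|<2$. This proves (\ref{few}).

The rest of the argument is in the spirit of Hartshorne's theorem \cite{H} on curves
of high self-intersection. By (\ref{large}), $L$ is nef and $L^2>0$. The class
$K_M+(1-s)L=-\Gamma'$ is not big, so Lemma \ref{scale} applies with $\tau\geq1-s$.
In case (i) of that lemma we would have $L^2\leq(L')^2\leq9/\tau^2<10$, contrary to
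(\ref{large}). So we are in case (ii), and the integer $L\cdot F=2/\tau$ is $1$ or
$2$.

If $L\cdot F=2$, then $\tau=1$ and every curve blown down is orthogonal to $L$. The
equation $(K_{M'}+L)^2=0$ gives $L^2=K_{M'}^2+2(2p(L)-2)\leq9+2\eta$, again contrary
to (\ref{large}).

If $L\cdot F=1$, then $\Gamma'\cdot F=1+s$. Let $E$ be a horizontal component of
$\Gamma'$, and put $d=E\cdot F\geq1$. Since $E-dL$ is orthogonal to $F$, its square
is nonpositive. By (\ref{large}) and (\ref{few}),
\[ E^2\leq2d\,E\cdot L-d^2L^2\leq d^2(2E\cdot L-L^2)\leq-20.\]
So by (\ref{selfint}) the coefficient of $E$ lies in $[\frac9{10},1]$. But $1+s$ is
not a sum of numbers in this interval. This last contradiction proves the lemma.
\end{proof}

Raise to $1$ all coefficients of $B$ which exceed $1-\epsilon$, and then lower them
to $1-\epsilon$ one at a time. Since $1-\epsilon$ is standard, Lemma \ref{lower}
applies at every step. Hence:

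\begin{prop}\label{truncate} The divisor $\Delta=\sum\min(b_i,1-\epsilon)D_i$ is
such that $K+\Delta$ is big, and $\vol(K+B)\geq\vol(K+\Delta)$.
\end{prop}

\subsection{Case 2, concluded: counting blowups}\label{count}
Let $\ell$ be the least common multiple of $1,\ldots,1300$, so that $\ell\Delta$ is
integral. Apply Lemma \ref{model} to $\Delta$, obtaining a model $M$, a set
$\mathcal{N}$, and a nef class $P=K_M+\Gamma$ with $P^2>0$. All coefficients of
$\Gamma$ lie in $[0,1-\epsilon]$. By (\ref{selfint}), the curves of $\mathcal{N}$
have $|E^2|\leq2/\epsilon$. We shall bound either $P^2$ from below or $\rho(M)$ from
above.

Let $\tau$ be the least number such that $K_M+\tau P$ is pseudoeffective. If
$K_M+tP$ is pseudoeffective for some $t\geq0$, then so is $K+\frac t{1+t}D$. Were
$t<\frac17$, the class $K+\frac18D$ would be a proper convex combination of this
class and the big class $K+D$, and so would be effective. Thus $\tau\geq\frac17$,
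and Lemma \ref{scale} applies with $L=P$. In case (i) of that lemma, set
$\lambda=0$.

Suppose first that $\lambda\geq1+\tau$, and put $\mu=\lambda/(1+\tau)\geq1$. The
class $W=P-\mu F$ is effective, because
\[ (1+\tau)W=(K_M+\tau P-\lambda F)+\Gamma.\]
So $P^2\geq\mu P\cdot F\geq P\cdot F>0$. If all curves of $\mathcal{N}$ are
vertical, then $P\cdot F=(K_M+\Delta_M)\cdot F\geq1/\ell$. If $E\in\mathcal{N}$ is
horizontal, then $W\cdot E\leq-1$, so $E$ occurs in $W$ with coefficient at least
$1/|E^2|\geq\epsilon/2$. In that case $P\cdot F=W\cdot F\geq\epsilon/2$. Either way,
$P^2\geq\min(1/\ell,\epsilon/2)$.

From now on suppose that $\lambda<1+\tau$. In case (i), let $M_0=M'$; then
$-K_{M_0}$ is nef with positive square, and $\rho(M_0)\leq9$. In case (ii), use
Lemma \ref{null} to blow down vertical curves of $M'$ until we reach a model $M_0$
with $\rho(M_0)=2$. In both cases, with $t=1/\tau\leq7$ and
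$\lambda'=\lambda/\tau<8$, the images of $P$ and $\Gamma$ on $M_0$ have classes
\[ P_0=-tK_{M_0}+\lambda'F,\qquad\Gamma_0=-(1+t)K_{M_0}+\lambda'F.\]
Consequently $\Gamma_0^2\leq832$ and $P_0\cdot\Gamma_0\leq744$.

Using (d), view $M$ as obtained from $M_0$ by blowing up points $x_1,\ldots,x_n$ in
succession. Let $E_k$ be the curve created by the $k$th blowup, and $e_k$ the class
of its total transform. Write $P=P_0-\sum\mu_ke_k$, where $\mu_k=P\cdot e_k\geq0$.
Then $\Gamma=\Gamma_0-\sum(\mu_k+1)e_k$, and so
$P\cdot\Gamma\leq P_0\cdot\Gamma_0\leq744$.

Call the $E_k$ \emph{special}. In case (ii), also call special the vertical
components of $\Gamma_0$. By adjunction these have class $F$, so they are disjoint
embedded spheres. At every stage the special curves thus have simple normal
crossings.

Let $\Gamma^h=\sum\gamma_iC_i$ be the nonspecial part of $\Gamma$. We have
$\sum\gamma_i\leq80$. Indeed, in case (ii) this sum is at most
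$\Gamma\cdot F\leq16$. In case (i), the components not orthogonal to $K_{M_0}$
contribute at most $-K_{M_0}\cdot\Gamma_0\leq72$. The others lie in a negative
definite subspace, where distinct curves are linearly independent, so there are at
most $8$ of them. By (\ref{selfint}), then,
\[ (\Gamma^h)^2\geq\sum\gamma_i^2C_i^2\geq
-\frac1\epsilon\sum\gamma_i(2+P\cdot C_i)\geq-\frac{904}{\epsilon}.\]
The image of $\Gamma^h$ on $M_0$ differs from $\Gamma_0$ by a nonnegative multiple
of $F$ (by zero in case (i)), so its square is at most $832$. If $m_k$ denotes the
multiplicity of the image of $\Gamma^h$ at $x_k$, we deduce that
\[ \sum m_k^2\leq832+904/\epsilon\leq2000/\epsilon.\]
Call $x_k$ \emph{heavy} if $m_k\geq\epsilon/2$, and \emph{light} otherwise. There
are at most $8000/\epsilon^3$ heavy points.

For a special curve $E$, let $a(E)\in[\epsilon,1]$ be $1$ minus its coefficient in
$\Gamma$. The inequality $P\cdot e_k\geq0$ reads
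\[ 1-a(E_k)\leq m_k-1+\sum_{E\ni x_k}\bigl(1-a(E)\bigr),\]
the sum being over the special curves through $x_k$. If there is at most one of
these, then $m_k\geq\epsilon$. So a light point $x_k$ lies on exactly two special
curves $E$ and $E'$, and
\begin{equation}\label{grow}
a(E_k)\geq a(E)+a(E')-m_k\geq\max\bigl(a(E),a(E')\bigr)+\epsilon/2.
\end{equation}

The more recently created of $E$ and $E'$ is some $E_j$, because the special curves
on $M_0$ are disjoint. Call $x_j$ the \emph{parent} of $x_k$. When $E_j$ is created
it meets at most two older special curves, so $x_j$ is the parent of at most two
light points. Every light point descends from a heavy point through a chain of light
points, and by (\ref{grow}) such a chain has length at most $2/\epsilon$. Therefore
\[ \rho(M)\leq R:=9+8000\,\epsilon^{-3}\,2^{1+2/\epsilon}.\]

The set $\mathcal{N}$ now has at most $R$ elements. By Hadamard's inequality, the
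absolute value $\delta$ of the determinant of its intersection matrix is at most
$(2/\epsilon)^R$. As $P$ is the projection of $K_M+\Delta_M$ to
$\mathcal{N}^\perp$, the class $\ell\delta P$ is integral. So the positive number
$P^2=P\cdot(K_M+\Delta_M)$ is at least $1/(\ell^2\delta)$. Together with Proposition
\ref{truncate}, this gives:

\begin{prop}\label{casetwo} If $K+\frac18D$ is not effective, then
$\vol(K+B)\geq\ell^{-2}(\epsilon/2)^R$.
\end{prop}

Propositions \ref{caseone} and \ref{casetwo} prove Theorem \ref{volume}. By
Proposition \ref{reduction}, Theorem \ref{main} follows with $c=1/v$.

\section{Proof of the corollaries}\label{cors}

\begin{proof}[Proof of Corollary \ref{sums}] By \cite[Theorem 1.1(iii)]{U}, the
hypotheses on the $F_i$ make $Z$ minimal. Minimality depends only on the oriented
smooth manifold (see the introduction of \cite{U}), so $Z$ is minimal for the
invariant symplectic form as well. If $g$ is the genus of the $F_i$, then
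$(K_{X_i}+F_i)^2=K_{X_i}^2+4(g-1)-F_i^2$. Since $F_1^2+F_2^2=0$, additivity of the
Euler characteristic and signature gives
\[ 2\chi(Z)+3\sigma(Z)=K_{X_1}^2+K_{X_2}^2+8(g-1)=a>0.\]
The condition $b_2(Z)>2$ excludes $\mathbb{C}P^2$ and $S^2\times S^2$. So $Z$ is of
general type, and Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{orb}] Form $\pi\co Y\to|O|$ as in Section
\ref{quot}. For any curve $C\subset Y$, the number $\pi^*K_O\cdot C$ is the
$\omega$-area of $\pi(C)$, which is nonnegative. So $\pi^*K_O$ is nef, and
Proposition \ref{resolve} gives $\vol(K_Y+B)=\int_O\omega^2>0$. Theorem
\ref{volume} now gives the result.
\end{proof}

\begin{thebibliography}{HMX}

\bibitem[A]{A} V. Alexeev, \emph{Boundedness and $K^2$ for log surfaces},
Internat. J. Math. \textbf{5} (1994), 779--810.

\bibitem[AM]{AM} V. Alexeev and S. Mori, \emph{Bounding singular surfaces of general
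type}, in Algebra, Arithmetic and Geometry with Applications, Springer, 2004,
143--174.

\bibitem[C1]{C1} W. Chen, \emph{On the orders of periodic diffeomorphisms of
$4$-manifolds}, Duke Math. J. \textbf{156} (2011), 273--310.

\bibitem[C2]{C2} W. Chen, \emph{Hurwitz-type bound, knot surgery, and smooth
$S^1$-four-manifolds}, Math. Z. \textbf{276} (2014), 267--279.

\bibitem[C3]{C3} W. Chen, \emph{Resolving symplectic orbifolds with applications to
finite group actions}, J. G\"okova Geom. Topol. \textbf{12} (2018), 1--39.

\bibitem[G]{G} R. Gompf, \emph{A new construction of symplectic manifolds}, Ann. of
Math. \textbf{142} (1995), 527--595.

\bibitem[HMX]{HMX} C. Hacon, J. McKernan and C. Xu, \emph{On the birational
automorphisms of varieties of general type}, Ann. of Math. \textbf{177} (2013),
1077--1111.

\bibitem[H]{H} R. Hartshorne, \emph{Curves with high self-intersection on algebraic
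surfaces}, Publ. Math. IH\'ES \textbf{36} (1969), 111--125.

\bibitem[K]{K} J. Koll\'ar, \emph{Log surfaces of general type; some remarks},
Contemp. Math. \textbf{162} (1994), 261--275.

\bibitem[KM]{KM} J. Koll\'ar and S. Mori, \emph{Birational Geometry of Algebraic
Varieties}, Cambridge University Press, 1998.

\bibitem[LL1]{LL1} T.-J. Li and A.-K. Liu, \emph{General wall crossing formula},
Math. Res. Lett. \textbf{2} (1995), 797--810.

\bibitem[LL2]{LL2} T.-J. Li and A.-K. Liu, \emph{The equivalence between SW and Gr
in the case where $b^+=1$}, Int. Math. Res. Not. (1999), 335--345.

\bibitem[LP]{LP} N. Lindsay and D. Panov, \emph{$S^1$-invariant symplectic
hypersurfaces in dimension $6$ and the Fano condition}, J. Topol. \textbf{12}
(2019), 221--285.

\bibitem[MW]{MW} M. Micallef and B. White, \emph{The structure of branch points in
minimal surfaces and in pseudoholomorphic curves}, Ann. of Math. \textbf{141}
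(1995), 35--85.

\bibitem[R]{R} R. Richberg, \emph{Stetige streng pseudokonvexe Funktionen}, Math.
Ann. \textbf{175} (1968), 257--286.

\bibitem[S]{S} J.-C. Sikorav, \emph{Singularities of $J$-holomorphic curves}, Math.
Z. \textbf{226} (1997), 359--373.

\bibitem[T]{T} C. H. Taubes, \emph{$SW\Rightarrow Gr$: from the Seiberg--Witten
equations to pseudo-holomorphic curves}, J. Amer. Math. Soc. \textbf{9} (1996),
845--918.

\bibitem[U]{U} M. Usher, \emph{Minimality and symplectic sums}, Int. Math. Res. Not.
(2006), Art. ID 49857.

\bibitem[V]{V} J. Varouchas, \emph{K\"ahler spaces and proper open morphisms}, Math.
Ann. \textbf{283} (1989), 13--52.

\bibitem[X]{X} G. Xiao, \emph{Bound of automorphisms of surfaces of general type},
I, Ann. of Math. \textbf{139} (1994), 51--77; II, J. Algebraic Geom. \textbf{4}
(1995), 701--793.

\bibitem[Z]{Z} W. Zhang, \emph{The curve cone of almost complex $4$-manifolds},
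Proc. Lond. Math. Soc. \textbf{115} (2017), 1227--1275.

\end{thebibliography}

\end{document}
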